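\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bx}{\mathbf{x}}
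\newcommand{\fl}{\mathfrak{l}}

\begin{document}

\title[A uniform bound for a family of Picard curves]{A uniform bound on torsion and Brauer groups for a family of Picard curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of the genus $3$ curve $y^3=(a-b)x(x-1)(x-a)(x-b)$ over $\Q$ or $\Q(\sqrt{-3})$. We prove that the order of the rational torsion subgroup of $J$ is bounded by an absolute constant. We also obtain a uniform bound for the transcendental Brauer group of the complement of such a curve in a rational surface.
\end{abstract}

\maketitle

\section{Introduction}

When a smooth curve is removed from a rational surface, the transcendental Brauer classes that appear are governed by the torsion of the Jacobian of the curve. Bounding them across a family therefore leads to the uniform boundedness conjecture, which predicts that the rational torsion of an abelian variety is bounded in terms of its dimension and the number field. In this article we prove that prediction, over $\Q$ and $\Q(\sqrt{-3})$, for the Jacobians $J_{a,b}$ of the genus $3$ curves
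\[
C_{a,b}\colon\quad y^3=(a-b)\,x(x-1)(x-a)(x-b),\qquad 0,1,a,b\text{ distinct}.
\]

\begin{thm}\label{thm}
There is an absolute constant $B$ with the following property. Let $a,b\in K=\Q(\sqrt{-3})$, and suppose that $J_{a,b}$ contains $\Z/n\Z$ or $\mu_n$ as a subgroup scheme over $K$. Then $n\le B$, and every prime factor of $n$ is less than $6^6$. In particular,
\[
\#J_{a,b}(K)_{\mathrm{tors}}\le B^6 .
\]
\end{thm}

A \emph{Picard curve} is a smooth curve $y^3=f(x)$ with $f$ a quartic. Every complex Picard curve is isomorphic to some $C_{a,b}$. The Jacobians with $a,b\in\Q$ are thus Zariski dense in a two-dimensional moduli space of generically simple abelian threefolds. No hypothesis is made on their reduction, and they can degenerate at any given finite set of primes.

\begin{cor}\label{cor}
Let $k$ be $\Q$ or $K$, and let $X$ be a smooth, projective, geometrically rational surface over $k$. Let $U\subset X$ be the complement of a curve $C$ that is isomorphic over $K$ to some $C_{a,b}$. Then
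\[
\#(\Br U/\Br_1U)\le B^6 .
\]
If $X$ is a del Pezzo surface and the class of $C$ is primitive in $\Pic\bar X$, then $\#(\Br U/\Br k)$ is also bounded by an absolute constant.
\end{cor}

Here $\Br_1U=\ker(\Br U\to\Br\bar U)$. The second statement applies, for example, to del Pezzo surfaces obtained by blowing up the plane at one or more points of the quartic $C_{a,b}$.

Let us describe the earlier work. V\'arilly-Alvarado~\cite{VA} conjectured that Brauer groups of K3 surfaces are uniformly bounded. Bright and Lyczak~\cite{BL} proved an analogue for the complement of a smooth anticanonical curve in a del Pezzo surface of degree at most $7$. Their boundary curve has genus $1$, and their arithmetic input is the uniform boundedness of torsion on elliptic curves, due to Mazur~\cite{Mazur} over $\Q$ and to Merel~\cite{Merel} in general. For boundary curves of higher genus that input has been missing.

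In higher dimension, torsion is easily bounded when there is potentially good reduction at a fixed prime. Cadoret and Tamagawa~\cite{CT} bounded the $\ell$-primary torsion in any one-parameter family, for each fixed prime $\ell$. Looper and Yap~\cite{LY} proved the analogue of the conjecture over function fields of characteristic $0$. Gao and Gu~\cite{GG} deduced the semistable case over number fields from a generalised Szpiro conjecture. The work closest to ours is that of Dimitrov and Ramakrishnan~\cite{DR}, on abelian threefolds with multiplication by an imaginary quadratic field. Under additional hypotheses, they obtain uniform results on the $\ell$-primary part for one prime $\ell$ at a time. Our treatment of prime powers follows their strategy.

The main task is to exclude all large primes. We follow Mazur's plan~\cite{Mazur}: map the moduli space to an abelian variety of rank $0$, and expand the map at a cusp. Picard modular surfaces carry holomorphic $1$-forms given by theta series, and their Albanese varieties have complex multiplication. This goes back to Shimura~\cite{Shimura}, Gelbart and Rogawski~\cite{GR} and Murty and Ramakrishnan~\cite{MR}, and we use the precise form proved by Liu~\cite{Liu}. It provides maps to the Fermat cubic. In general their values at a Picard curve lie on a twist of that cubic which varies with the curve, so that its rank is unknown. We find theta series for which the twist by the parameters $a,b$ cancels, using one construction for primes split in $K$ and another for inert primes. Their Fourier--Jacobi expansions then have a dominant term $5$-adically.

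\begin{remark}
The factor $a-b$ in the equation is what makes this cancellation happen, and we do not treat arbitrary cubic twists. The restriction on the field comes from the need for rank $0$. V\'arilly-Alvarado's conjecture for K3 surfaces is not addressed by our method.
\end{remark}

\section{Proof of the theorem}

Put $\zeta=e^{2\pi i/3}$, $\cO=\Z[\zeta]$ and $\delta=\zeta-\bar\zeta=\sqrt{-3}$. Let $\bA$ and $\bK$ be the rings of finite ad\`eles of $\Q$ and $K$, and let $K^1\subset\bK^1$ be the groups of elements of norm $1$. The absolute Galois group of a field $k$ is $\Gamma_k$, and $T$ denotes the adelic Tate module.

Let $E$ be the Fermat cubic, with its natural action of $\cO$. Classically $E(K)=E[3]$. The group $\Gamma_K$ acts on $TE$ by a character $\varepsilon\colon\Gamma_K\to\hat\cO^\times$. If $\pi\equiv1\bmod3$ is a prime of $\cO$, then the components of $\varepsilon$ prime to $\Nm\pi$ are unramified at $\pi$ and send Frobenius to $\pi$.

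Let $L=\cO e\oplus\cO g\oplus\cO f$ be the Hermitian lattice, linear in the first variable, in which $(e,f)=(f,e)=(g,g)=1$ and the other products of basis vectors vanish. Let $G$ be the unitary group of $V=L\otimes\Q$, and let $\cG=\prod_p\cG_p\subset G(\bA)$ be the stabiliser of $L$. Write $\cG(\delta)\supset\cG(3)$ for the principal congruence subgroups.

The space $\bar L=L/\delta L$ is a quadratic space over $\F_3$. Writing $\gamma\equiv1+\delta S_\gamma\bmod3$ identifies $\cG(\delta)/\cG(3)$ with the self-adjoint endomorphisms of $\bar L$. For $w\in\Z$ and $n\in\bar L$, define a homomorphism $\cG(\delta)\to\F_3$ by
\[
\chi_{w,n}(\gamma)=w\,(S_\gamma n,n)-\tr S_\gamma .
\]

\subsection{The Galois representation}

Let $J$ be the Jacobian of a smooth curve $y^3=c\prod_{i=1}^4(x-a_i)$ over a field $k\supset K$, with $a_i\in k$. The automorphism $y\mapsto\zeta y$ gives an action of $\cO$ on $J$ of signature $(2,1)$. The principal polarisations make $\Hom_\cO(TE,TJ)$ into a Hermitian module isometric to $\hat L$. A choice of isometry $\eta$ gives a representation $\rho\colon\Gamma_k\to\cG$.

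Write $[t]\colon\Gamma_k\to\F_3$ for the Kummer character of $t\in k^\times$, and put $[ij]=[a_i-a_j]$.

\begin{lem}\label{lem:descent}
The image of $\rho$ lies in $\cG(\delta)$. There is an isometry of $\bar L$ with $\{n\in\F_3^4:\sum n_i=0\}$, equipped with the form $-\sum n_i^2$, such that, up to one common sign,
\[
(S_\rho n,n)=[c]\sum_in_i^2+\sum_{i<j}[ij](n_i-n_j)^2,\qquad \tr S_\rho=\sum_{i<j}[ij].
\]
In particular, the vectors $v_0=(1,1,1,0)$ and $v=(1,1,-1,-1)$ satisfy
\[
\chi_{1,v_0}\circ\rho=\pm([12]+[13]+[23]),\qquad \chi_{1,v}\circ\rho=\pm([c]-[12]-[34]).
\]
\end{lem}

\begin{proof}
For $n\in\Z^4$ of sum zero, put $D_n=\sum n_i\,(a_i,0)$ and $f_n=\prod(x-a_i)^{n_i}$, so that $f_n$ has divisor $3D_n$. The classes $D_n$ identify $J[\delta]$ with the stated space. As $J[\delta]$ and $E[3]$ are rational, $\rho$ takes values in $\cG(\delta)$.

A generator of the $\cO$-module $E[3]$ identifies $J[3]$ with $L/3L$, and $J[\delta]$ with $\bar L$. Up to sign, the form on $\bar L$ is the Weil pairing of the isogeny $\delta$. Monodromy shows that it is invariant under permutations of the $a_i$. These act absolutely irreducibly, so the form is $\pm\sum n_i^2$. The sign is negative because $\bar L$ has discriminant $-1$.

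The cocycle $\sigma\mapsto S_{\rho(\sigma)}n$ is the image of $D_n$ under the connecting map for $\delta$. By the standard description of that map~\cite{Schaefer}, $(S_\rho n,n)=\pm[f_n(D_n)]$, where $f_n$ is evaluated at its zeros and poles by taking leading coefficients. In the local parameter $y$, the function $x-a_i$ has leading coefficient $(c\prod_{j\ne i}(a_i-a_j))^{-1}$. Hence, modulo cubes,
\[
f_n(D_n)^{-1}=c^{\sum n_i^2}\prod_{i<j}(a_i-a_j)^{(n_i-n_j)^2}.
\]
Finally, the form $\sum n_i^2$ corresponds to a scalar, which has trace $0$. The form $(n_i-n_j)^2$ corresponds to orthogonal projection onto a vector of norm $1$, which has trace $1$.
\end{proof}

Unless stated otherwise, from now on $k=K$ and $J=J_{a,b}$, with $(a_1,\dots,a_4)=(1,0,a,b)$. Then
\begin{equation}\label{eq:key}
(v,v)=-1\qquad\text{and}\qquad\chi_{1,v}\circ\rho=0 .
\end{equation}

\begin{lem}\label{lem:det}
There is a character $\beta\colon\Gamma_K\to\mu_3\subset\cO^\times$ such that $\det\rho=\beta\bar\varepsilon/\varepsilon$. The representation $\rho'=\beta^{-1}\rho$ satisfies $\chi_{-1,v}\circ\rho'=0$.
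\end{lem}

\begin{proof}
Put $\beta=(\varepsilon/\bar\varepsilon)\det\rho$. Its components form a compatible system of characters with Frobenius values in $K$. Their Hodge--Tate weights vanish, since $J$ has signature $(2,1)$. So they have finite order, and $\beta$ takes values in $\cO^\times$.

Write $S=S_{\rho(\sigma)}$. Since $\varepsilon\equiv1\bmod3$, we have $\beta(\sigma)\equiv1+\delta\tr S\bmod3$. Thus $\beta(\sigma)\in\mu_3$ and $S_{\rho'(\sigma)}=S-\tr S$. By~\eqref{eq:key},
\[
\chi_{-1,v}(\rho'(\sigma))=-(Sv,v)+(v,v)\tr S-\tr S=-3\tr S=0.\qedhere
\]
\end{proof}

\subsection{The Weil representation}

We recall some standard facts; see \cite{GR,Kudla}. Let $N\subset G$ be the unipotent group of the elements
\[
n(y,z)\colon\quad e\mapsto e,\quad g\mapsto g-\bar ye,\quad f\mapsto f+yg+ze\qquad(z+\bar z=-y\bar y).
\]
Its centre consists of the elements $n_t=n(0,t\delta)$. Let $d(z)$ multiply $e,g,f$ by $\bar z,1,z^{-1}$ respectively.

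Let $\psi$ be one of the two characters $t\mapsto e^{\pm2\pi it}$ of $\bA/\hat\Z=\Q/\Z$, and put $\langle x,y\rangle=\Tr((x,y)/\delta)$. For an integer $w>0$, let $\cS_w=\bigotimes'_p\cS_{w,p}$ be the smooth irreducible representation of the Heisenberg group given by operators $h(x)$, $x\in V\otimes\bA$, with
\[
h(x)h(y)=\psi(\tfrac w2\langle x,y\rangle)\,h(x+y).
\]
Let $\cS^0_w$ be its space of coinvariants under $h(\bK e)$. For $\phi\in\cS_w$ and $\alpha\in\bK$, write $\phi(\alpha)\in\cS_w^0$ for the image of $h(\alpha f)\phi$. This identifies $\cS_w$ with the space of locally constant, compactly supported functions $\bK\to\cS_w^0$. We have
\begin{equation}\label{eq:heis}
(h(xf)\phi)(\alpha)=\phi(\alpha+x),\qquad (h(xe)\phi)(\alpha)=\psi(w\Tr(\alpha\bar x/\delta))\,\phi(\alpha),
\end{equation}
while $h(\bK g)$ acts on the values, irreducibly on $\cS_w^0$.

Let $\nu\colon\bK^\times\to\CC^\times$ be the finite part of the Hecke character of $E$, or of its conjugate. It is unramified away from $3$, and on $K^\times$ it is $\alpha\mapsto\alpha^{-1}$ or $\alpha\mapsto\bar\alpha^{-1}$. The Weil representation with splitting character $\nu|\cdot|^{-1/2}$ is a smooth action of $G(\bA)$ on $\cS_w$, factoring over the primes. It satisfies $\gamma h(x)\gamma^{-1}=h(\gamma x)$ and
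\begin{equation}\label{eq:weil}
(n\phi)(0)=\phi(0)\quad(n\in N(\bA)),\qquad (d(z)\phi)(\alpha)=\nu(z)\phi(z\alpha).
\end{equation}
It follows that
\begin{equation}\label{eq:unip}
\begin{aligned}
(n_t\phi)(\alpha)&=\psi(wt\Nm\alpha)\,\phi(\alpha),\\
(n(y,z)^{-1}\phi)(1)&=\psi(-\tfrac w2\Tr(z/\delta))\,h(yg)\,\phi(1).
\end{aligned}
\end{equation}
The second formula makes $\cS_w^0$ an irreducible representation of $N(\bA)$, in such a way that $\phi\mapsto\phi(1)$ is equivariant.

Let $M\subset V$ be an $\cO$-lattice on which $w(\ ,\ )$ is integral, with dual $M^*$ for this form. Then $x\mapsto\psi(\frac w2(x,x))h(x)$ is a homomorphism on $\hat M$. Its fixed space $\cS_w^M$ is irreducible under $h(M^*)$, of dimension $[M^*:M]^{1/2}$. For a fractional ideal $\mathfrak a$, formulas \eqref{eq:heis} and~\eqref{eq:unip} give
\begin{equation}\label{eq:lattice}
\cS_w^M=\{1_{\hat{\mathfrak a}}\cdot s: s\in(\cS_w^0)^{N(\hat\Z)}\}\quad\text{if}\quad M=w^{-1}\bar{\mathfrak a}^{-1}e\oplus\cO g\oplus\mathfrak af .
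\end{equation}
The same statements hold locally. For $p\nmid w$, let $\phi_p^\circ$ span the line $\cS_{w,p}^L$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item If $p\nmid3w$, then $\cG_p$ fixes $\phi_p^\circ$.
\item If an inert prime $p$ divides $w$ exactly once, then $\cG_p$ fixes no non-zero vector of $\cS_{w,p}$.
\item Let $w=\ell\ge5$ be an inert prime, let $H\subset L/\ell L$ be an isotropic $\cO/\ell$-line, and put $M=L+\ell^{-1}H$. If $\gamma\in\cG_\ell$ preserves $H$ and acts trivially on $H^\perp/H$, then $\gamma$ acts trivially on $\cS^M_{w,\ell}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $\cG_p$ acts on $\phi_p^\circ$ by a character. Since $\phi_p^\circ(0)\ne0$, this character is trivial on $N(\Z_p)$ and on $d(\cO_p^\times)$ by~\eqref{eq:weil}. The conjugates of $N(\Z_p)$ generate the subgroup of determinant $1$, and $d(\cO_p^\times)$ realises every determinant.

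(2) A fixed vector is fixed by $n_t$ for $t\in\Z_p$. By~\eqref{eq:unip} it is supported on $\cO_p$, and so by~\eqref{eq:heis} it is fixed by $h(p^{-1}\cO_pe)$. By symmetry it is also fixed by $h(p^{-1}\cO_pf)$. Some commutator of these operators is a scalar different from $1$, so the vector is zero.

(3) We may assume that $H$ is spanned by $e$. The elements $\gamma$ in question form a group acting trivially on $M^*/M\cong H^\perp/H$. They commute with $h(M^*)$ on $\cS^M_{w,\ell}$, and so act by a character. Evaluating at $0$ as in (1), we see that the character is trivial on $N(\Z_\ell)$ and on $d(\cO_\ell^\times)$. Exchanging $e$ and $f$ takes $M$ to another lattice of the shape~\eqref{eq:lattice}. So the character is also trivial on those elements of the opposite group $N^-$ that are congruent to $1$ modulo $\ell$.

By the Iwahori factorisation, it remains to treat the elements $r(z)$ that fix $e,f$ and multiply $g$ by $z$, where $z\bar z=1$ and $z\equiv1\bmod\ell$. These form a group isomorphic to $\Z_\ell$. Take $n=n(1,-\frac12)$, and let $n^-\in N^-$ send $e$ to $e+\ell\delta g-\frac32\ell^2f$. Factor $nn^-$ as an element of $N^-$, times a diagonal element, times an element of $N$. The diagonal factor acts trivially and has determinant $1$. It equals $d(z)r(z/\bar z)$, where $\bar z\equiv1-\ell\delta\bmod\ell^2$ is the coefficient of $e$ in $nn^-e$. So $r(z/\bar z)$ acts trivially, and it is a topological generator.
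\end{proof}

\subsection{Maps to the Fermat cubic}

Let $\cD$ be the ball of negative lines in $V\otimes_K\CC$. We give the line spanned by $f+ug+\delta\tau e$ the coordinates $(u,\tau)$. The actions of $N(\Q)$ and $d(K^\times)$ extend to all of $\CC^2$, with
\[
n_t(u,\tau)=(u,\tau+t),\qquad d(\alpha)(u,\tau)=(\alpha u,\Nm(\alpha)\tau).
\]
For an open subgroup $\cH\subset\cG$, let $Y_\cH$ be the canonical model over $K$ of the Picard modular surface $G(\Q)\backslash\cD\times G(\bA)/\cH$. The group $G(\bA)$ acts on this tower, and the scalars $K^1$ act trivially. By the moduli interpretation \cite[\S3]{RSZ}, the triple $(E,J,\eta)$ defines a $\bar K$-point $\bx$ of the tower, with $\sigma\bx=\bx\rho(\sigma)$.

Put $\tilde\Omega=\varinjlim_\cH\Mor_K(Y_\cH,E)\otimes_\cO\CC$. Each $F\in\tilde\Omega$ has a value $F(\bx)$ in $E(\bar K)\otimes_\cO\CC$, and
\begin{equation}\label{eq:galois}
\sigma(F(\bx))=(\rho(\sigma)F)(\bx).
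\end{equation}
Let $\Omega$ be the quotient of $\tilde\Omega$ by the span of the maps that are constant on each geometric component. Equivalently, $\Omega$ is formed from homomorphisms of the Albanese varieties to $E$.

\begin{thm}[{Liu \cite[Theorem~1.1]{Liu}}]\label{thm:liu}
For a suitable choice of $\psi$ and $\nu$ as above, there is an isomorphism of $G(\bA)$-modules
\[
\Omega\cong\bigoplus_w\bigoplus_\omega\cS_w(\omega).
\]
Here $w\ge1$ runs over the squarefree products of inert primes, which represent $\Q_{>0}/\Nm K^\times$. The index $\omega$ runs over the characters of $\bK^1/K^1$, and $\cS_w(\omega)$ is the largest quotient of $\cS_w$ with central character $\omega$.
\end{thm}

We obtain equivariant maps $\cS_w\to\Omega$, written $\phi\mapsto F_\phi$, which we are free to rescale on each summand. We first use the theorem to determine the action at $3$. For $n\in\bar L$, choose a lift to $L_3$ and put $\phi_n=h(\delta^{-1}n)\phi_3^\circ$.

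\begin{prop}\label{prop:three}
Let $w$ be $1$ or an inert prime. For $\gamma\in\cG_3\cap\cG(\delta)$ and $n\in\bar L$, we have $\gamma\phi_n=\psi(\chi_{w,n}(\gamma)/3)\,\phi_n$.
\end{prop}

\begin{proof}
Let $\upsilon_w$ be the character by which $\cG_3$ acts on $\phi_3^\circ$. The Heisenberg relation gives
\begin{equation}\label{eq:char}
\gamma\phi_n=\upsilon_w(\gamma)\,\psi(w(S_\gamma n,n)/3)\,\phi_n .
\end{equation}
So we must show that $\upsilon_w(\gamma)=\psi(-\tr S_\gamma/3)$. We do this by comparison with an explicit map, familiar from the study of Hirzebruch's ball quotients.

Apply Lemma~\ref{lem:descent} with $k=K(a_1,\dots,a_4)$ and $c=1$. The field $k(J[3])$ is generated by the cube roots of the six differences $a_i-a_j$, and has group $\cG(\delta)/\cG(3)$ over $k$. By Torelli's theorem, the function field of $Y_{\cG(\delta)}$ is the subfield $k_0\subset k$ generated by the ratios of these differences. The function field of $Y_{\cG(3)}$ is an extension of $k_0$ inside $k(J[3])$. It has degree $3^5$, as only the scalars act trivially, so it is generated by the cube roots of the ratios. We therefore have a non-constant map
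\[
F^*=\bigl(\sqrt[3]{a_1-a_2}:\sqrt[3]{a_2-a_3}:\sqrt[3]{a_3-a_1}\bigr)\colon Y_{\cG(3)}\to E,
\]
which is a morphism because $Y_{\cG(3)}$ is smooth. Multiplying the coordinates of $E$ by cube roots of unity multiplies its invariant differential by their product. By Lemma~\ref{lem:descent}, the group $\cG(\delta)$ thus acts on $F^*\in\Omega$ by $\psi(\pm\chi_{1,v_0}/3)$. By Lemma~\ref{lem:local}(2), $F^*$ lies in the summands with $w=1$. Hence this character occurs in $\cS_{1,3}$.

A vector of $\cS_{1,3}$ fixed by $\cG_3\cap\cG(3)$ is fixed by $n_t$ for $t\in3\Z_3$. It is therefore supported on $\delta^{-1}\cO_3$, and fixed by $h(\delta\cO_3e)$. The $\cG_3$-translates of $e$ span $L_3$, so the vector is fixed by $h(\delta L_3)$. Consequently it lies in the span of the $\phi_n$, and the character of $F^*$ is one of the characters~\eqref{eq:char}.

In particular $\upsilon_1$ is trivial on $\cG_3\cap\cG(3)$. On $\cG_3\cap\cG(\delta)$ it is then given by a linear form in $S_\gamma$ that is invariant under conjugation by $\cG_3$. As $L_3$ has an orthogonal basis of vectors of norm $-1$, invariance under signed permutations shows that this form is $A\tr S_\gamma$ for some $A\in\F_3$. Thus, for some $n\in\bar L$,
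\[
A\tr S+(Sn,n)=\pm\bigl((Sv_0,v_0)-\tr S\bigr)
\]
for all self-adjoint $S$. Taking $S=(\cdot,x)x$ gives $(A\pm1)(x,x)=\pm(x,v_0)^2-(x,n)^2$. The right side has rank at most $2$, so both sides vanish. Since $-1$ is not a square in $\F_3$, the sign is $+$ and $A=-1$. This settles the case $w=1$.

Now let $w\equiv-1\bmod3$. Scaling by $\sqrt{-w}\in\Z_3^\times$ identifies the Heisenberg representation $\cS_{w,3}$ with the complex conjugate of $\cS_{1,3}$. The two resulting actions of $G(\Q_3)$ differ by a character, which factors through the determinant. On $\cG_3\cap\cG(\delta)$, the character $\upsilon_1$ factors through the determinant, and so $\upsilon_w$ does too. By~\eqref{eq:weil}, both take the value $\nu(z)$ at $d(z)$, for $z\in1+\delta\cO_3$. These elements realise all determinants of $\cG_3\cap\cG(\delta)$, so $\upsilon_w=\upsilon_1$ on that group.
\end{proof}

Next we compute Fourier--Jacobi expansions; compare~\cite{GR}. For rational $m>0$, let $\Theta_m$ be the space of holomorphic functions $\theta(u)e^{2\pi im\tau}$ on $\CC^2$ that are invariant under some subgroup of finite index in $N(\Z)$. By the classical theory of theta functions, the action of $N(\Q)$ extends to a smooth irreducible representation of $N(\bA)$ on $\Theta_m$.

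Fix an invariant differential on $E$. For $F\in\Omega$, let $\int F$ be a primitive of its pull-back to $\cD\times\{1\}$. The pull-back is holomorphic along the toroidal boundary. So $\int F$ is a function of $u$ plus a series of terms in the spaces $\Theta_m$, which we call its \emph{positive part}.

\begin{lem}\label{lem:fj}
There are an $N(\bA)$-isomorphism $s\mapsto\theta_s$ from $\cS^0_w$ to $\Theta_w$, and a scaling of $\phi\mapsto F_\phi$, such that the positive part of $\int F_\phi$ is
\[
\sum_{\alpha\in K^\times}\nu(\alpha)\,\theta_{\phi(\alpha)}\circ d(\alpha).
\]
\end{lem}

\begin{proof}
First consider the summand belonging to a single $\omega$. The term of index $m$ defines an $N(\bA)$-equivariant map $c_m\colon\cS_w\to\Theta_m$. These maps are not all zero. Otherwise every pulled-back differential would be invariant under a lattice in $\mathrm{SU}(2,1)$ and under all real $n_t$. It would then be invariant under $\mathrm{SU}(2,1)$, and so would vanish.

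By~\eqref{eq:unip}, $c_m(\phi)$ depends only on the restriction of $\phi$ to the set where $\Nm\alpha=\pm m/w$, with a sign determined by $\psi$. A non-zero rational number that is a norm at all finite places is a global norm. So the sign is $+$, and only the indices $w\Nm\alpha$ with $\alpha\in K^\times$ occur. The group $d(K^\times)$ permutes these transitively, so $c_w\ne0$. The representations $\cS_w^0$ and $\Theta_w$ now have the same central character, and we fix an isomorphism $s\mapsto\theta_s$.

Send $\phi$ to the function $z\mapsto(z\phi)(1)$ on the group of scalars $\bK^1$. The value $(z\phi)(1)$ is the image of $\phi(z^{-1})$ under an automorphism of $\cS_w^0$. So this identifies the space of restrictions to $\bK^1$ with $C_c^\infty(\bK^1)\otimes\cS_w^0$. The scalars act by translation on the first factor, and $N(\bA)$ acts on the second. By Schur's lemma and the uniqueness of Haar measure, $c_w(\phi)$ is a fixed non-zero multiple of $\theta_s$, where
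\[
s=\int_{\bK^1}\omega(z)^{-1}(z\phi)(1)\,dz .
\]
Give $\bK^1/K^1$ volume $1$, and scale the summand so that the multiple is $1$.

Now sum over $\omega$. By Fourier inversion, the term of index $w$ in $\int F_\phi$ is $\sum_{z\in K^1}\theta_{(z\phi)(1)}$. This is a sum of contributions from the individual values $\phi(z)$, which can be prescribed independently. The contribution of $\phi(1)$ is $\theta_{\phi(1)}$. Finally, $\int F_\phi=(\int F_{d(\alpha)\phi})\circ d(\alpha)$ up to a constant. By~\eqref{eq:weil}, the contribution of each $\phi(\alpha)$ is as stated.
\end{proof}

\subsection{Points near the boundary}

For $\cH\subset\cG$ open, put $\cB_\cH=(N(\Q)\cap\cH)\backslash\CC^2$. This is the complement of the zero section in an algebraic line bundle over an elliptic curve. For $\cB=\cB_\cG$, the curve is $\CC/\cO$ and the bundle is that of the divisor $-[0]$. The $N(\Z)$-invariants in $\Theta_w$ are thus the sections of the bundle of $w[0]$.

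Fix a field isomorphism $\CC\cong\CC_5$. In this subsection and the next, $|\cdot|$ is the resulting $5$-adic absolute value, and a \emph{unit} is a number of absolute value $1$. We use the following facts about arithmetic toroidal compactifications. See \cite{Larsen} and \cite[Theorem~6.4.1.1]{Lan}, and see \cite{Lan2} for the comparison with analytic coordinates.

Suppose that $\cG_5\subset\cH\subset\cG(3)$. Over the integers of the maximal unramified extension of $\Q_5$, the surface $Y_\cH$ has a smooth proper compactified model. A point specialises to the boundary exactly when its abelian threefold does not have potentially good reduction. The formal completion along the boundary component attached to $e$ is the completion, along the zero section, of a model of the line bundle above. Over $\CC$ this identification is the one given by $(u,\tau)$. The models give norms on the $\cB_\cH$, compatible with change of level, for which $(0,0)$ has norm $1$. The points specialising to this component form the open unit disc bundle. At such points the flag $\cO e\subset e^\perp$ corresponds, away from $5$ and modulo $\cH$, to the weight filtration of the Raynaud uniformisation.

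For $q\in\CC^2$, write $\|q\|$ for the norm of its image in $\cB$. For non-zero $\alpha\in\cO$, the map $d(\alpha)$ induces an endomorphism of $\cB$ that fixes $(0,0)$ and is homogeneous of degree $\Nm\alpha$. Hence
\begin{equation}\label{eq:norm}
\|d(\alpha)q\|=\|q\|^{\Nm\alpha}\qquad\text{for all }\alpha\in K^\times .
\end{equation}

Assume for the rest of this subsection that $J$ does not have potentially good reduction at $5$. As $K$ has class number $1$, the group $\cG$ is transitive on the boundary components at every level. We can therefore choose $\eta$ so that $\bx$ specialises to the component attached to $e$ at all levels prime to $5$. We remain free to change $\eta$ by $N(\hat\Z)$.

Given $\phi\in\cS_w$, the stabiliser of the line $\CC\phi$ in $\cG$ acts on that line by a character. By averaging, $F_\phi$ has a lift $\tilde F_\phi\in\tilde\Omega$ on which this compact group acts by the same character.

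\begin{prop}\label{prop:nonzero}
Suppose that $\phi\in\cS_w$ has the following properties.
\begin{enumerate}
\item[(a)] It is fixed by $\cG_5$, and by every element of $\cG(3)$ that lies in the image under $\rho$ of the inertia group at $5$.
\item[(b)] It is supported on $\alpha_0(1+\delta\hat\cO)$, where $\alpha_0^{-1}\in\delta\cO\setminus3\cO$. Moreover $\phi(\alpha_0\alpha)=\kappa(\alpha)s$, with $|\kappa|\le1$ and $\kappa(1)=1$, where $\theta_s$ is a function on $\cB$ whose zeros lie over $\delta^{-1}\cO/\cO$.
\item[(c)] The sum $\sum_{\alpha\in\mu_3}\nu(\alpha)\kappa(\alpha)\,\theta_s\circ d(\alpha)$ is a unit multiple of $\theta_s$.
\end{enumerate}
Then $\tilde F_\phi(\bx)\ne0$.
\end{prop}

\begin{proof}
Put $F=\tilde F_\phi$, and let $\cH$ be the stabiliser of $\phi$ in $\cG(3)$. Then $F$ is a linear combination of morphisms $Y_\cH\to E$. These extend to the smooth compactified model, since $E$ has good reduction at $5$. By (b) and~\eqref{eq:unip}, the element $n_1\in N(\Z_3)$ multiplies $F$ by a non-trivial cube root of unity. This element fixes the boundary component attached to $e$ pointwise, so $F$ vanishes there.

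Regard $\bx$ as a point of the unit disc bundle in $\cB_\cH$, and lift it to $q=(u,\tau)\in\CC^2$. The $5$-adic logarithm of $E$ is $\cO$-linear, so it extends to $E(\CC_5)\otimes_\cO\CC$. Each of our morphisms sends the open disc through $q$ into a residue disc of $E$. Hence $\log F$ is given on this disc by a convergent power series. Its constant term is zero. Its other coefficients are determined by the formal expansion of the pulled-back differential, and so by Lemma~\ref{lem:fj}. Putting $q'=d(\alpha_0)q$, we find
\begin{equation}\label{eq:series}
\log F(\bx)=\nu(\alpha_0)\sum_{\alpha\in1+\delta\cO}\nu(\alpha)\kappa(\alpha)\,\theta_s(d(\alpha)q').
\end{equation}

We claim that $\theta_s(q')\ne0$. Otherwise $\alpha_0u\in\delta^{-1}\cO$, and so $u\in\cO$. The vector $g-\bar ue\in L$ then has norm $1$, and is orthogonal to $f+ug+\delta\tau'e$ for every $\tau'$. So the punctured complex disc over $u$ parametrises principally polarised threefolds having $E$ as a polarised direct factor. The closure of the decomposable locus therefore contains the formal disc over $u$, and hence the $5$-adic disc. This is impossible, as the Jacobian of a smooth curve is indecomposable.

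Next we bound $\|q'\|$. The image of inertia in $\cG(\delta)/\cG(3)$ is tame, so has order at most $3$. By (a), the image of $\bx$ in $Y_\cH$ is defined over a field of ramification index at most $3$. If $t>0$ is minimal with $n_t\in N(\Q)\cap\cH$, then a local equation of the boundary has absolute value $\|q\|^{1/t}$ at $\bx$. So $\|q\|^{1/t}\le5^{-1/3}$. As $n_t$ fixes $\phi$, the number $tw\Nm\alpha_0$ is a positive integer. Now~\eqref{eq:norm} gives $\|q'\|^w\le5^{-1/3}$.

Up to a constant, $|\theta_s|$ is $\|\cdot\|^w$ times the product of the $5$-adic distances, on $\CC/\cO$, to the zeros of $\theta_s$. Multiplication by $\alpha\in1+\delta\cO$ fixes these zeros and does not increase distances. Since $5$ is inert, $|\nu(\alpha)|=|\alpha|^{-1}$. The term of the sum~\eqref{eq:series} indexed by $\alpha$ therefore has absolute value at most
\[
|\alpha|^{-1}\,5^{-(\Nm\alpha-1)/3}\,|\theta_s(q')| .
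\]
If $5^j$ divides $\alpha$, then $\Nm\alpha\ge25^j$. So this bound is less than $|\theta_s(q')|$ whenever $\Nm\alpha>1$. By (c), the terms with $\Nm\alpha=1$ have a sum of absolute value exactly $|\theta_s(q')|$. Hence $\log F(\bx)\ne0$.
\end{proof}

\subsection{Subgroups of large prime order}

For split primes we need twists of $E$ of rank $0$. If $\fl$ is a prime of $\cO$ of prime norm $\ell$, let $\varepsilon_\fl\colon\Gamma_K\to\F_\ell^\times$ be the reduction of $\varepsilon$.

\begin{lem}\label{lem:rank}
Suppose that $\ell>7$. Every complex character $\xi_0$ of $\mu_3\subset\F_\ell^\times$ extends to a character $\xi$ of $\F_\ell^\times$ such that $\xi\circ\varepsilon_\fl$ does not occur in $E(\bar K)\otimes_\cO\CC$.
\end{lem}

\begin{proof}
By Rubin's extension~\cite{Rubin} of the Coates--Wiles theorem, $\xi\circ\varepsilon_\fl$ does not occur if
\[
L(\xi,s)=\sum_{\alpha\equiv1\bmod3,\ \alpha\notin\fl}\xi(\alpha)\,\bar\alpha\,(\Nm\alpha)^{-s}
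\]
is non-zero at $s=1$. Let $\mathcal E(z)$ be the value at $s=1$ of the continuation of $\sum_{x\in z+\cO}\bar x(x\bar x)^{-s}$. By Kronecker's formula, $\mathcal E$ is the Weierstrass zeta function of $\cO$ minus an $\mathbb R$-linear function of $z$. Write $\fl=(\pi)$ with $\pi\equiv1\bmod3$. Splitting the sum into classes modulo $3\pi$ gives
\[
L(\xi,1)=(3\pi)^{-1}\sum_{t\in\F_\ell^\times}\xi(t)\,\mathcal E(\tfrac13+ty_0)
\]
for a generator $y_0$ of $\fl^{-1}/\cO$.

Extend $\xi_0$ to $\mu_6$ by $\xi_0(-1)=1$. If $L(\xi,1)=0$ for all extensions $\xi$, then the function
\[
y\longmapsto\sum_{t\in\mu_6}\xi_0(t)\,\mathcal E(\tfrac13+ty)
\]
vanishes at all $\ell-1$ non-zero points of $\fl^{-1}/\cO$. The non-holomorphic terms cancel between $t$ and $-t$. So this is an elliptic function with exactly six simple poles, and $\ell-1\le6$.
\end{proof}

\begin{prop}\label{prop:large}
If $\ell>6^6$ is prime, then $J$ contains neither $\Z/\ell\Z$ nor $\mu_\ell$.
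\end{prop}

\begin{proof}
Suppose that it contains one of them. If $J$ has potentially good reduction at $5$, then by~\cite{ST} a Frobenius element acts on $T_\ell J$ with integral characteristic polynomial $Q$, whose roots have complex absolute value $5$. Either $1$ or $25$ is a root modulo $\ell$. By duality, $1$ is a root in both cases. So $\ell$ divides $Q(1)$, although $0<Q(1)\le6^6$.

We are therefore in the situation of the previous subsection, and choose $\eta$ as there. Since $(v,v)=-1$ is not a square in $\F_3$, the coefficient of $f$ in $v$ is non-zero. Changing $\eta$ by $N(\Z_3)$, we may assume that $v=\pm(e+f)$. By~\eqref{eq:heis}, $\phi_v$ is then supported on $\mp\delta^{-1}+\cO_3$, where its values are roots of unity times $\phi_3^\circ(0)$. We will apply Proposition~\ref{prop:nonzero} to a vector
\[
\phi=\phi_v\otimes\phi_\ell\otimes\bigotimes_{p\ne3,\ell}\phi_p^\circ
\]
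chosen so that $\tilde F_\phi(\bx)=0$. The cyclotomic character is $\varepsilon\bar\varepsilon$. So our subgroup gives a non-zero $P\in L/\ell L$ on which $\rho$ acts by the character $\lambda=\varepsilon^{-1}$ or $\lambda=\bar\varepsilon$.

\smallskip
\emph{Inert primes.} Take $w=\ell$. Since $\lambda\bar\lambda\ne1$, the line $H=\cO P$ is isotropic. The representation $\rho$ acts on $H$ by $\lambda$, and on $(L/\ell L)/H^\perp$ by $\bar\lambda^{-1}$. As $\lambda/\bar\lambda=\bar\varepsilon/\varepsilon$, Lemma~\ref{lem:det} shows that it acts on $H^\perp/H$ by $\beta$.

Put $M=L+\ell^{-1}H$, and take any $\phi_\ell\in\cS_{w,\ell}^M$. Then $\rho'=\beta^{-1}\rho$ fixes $\phi$. Away from $3$ this is Lemma~\ref{lem:local}, and at $3$ it follows from Proposition~\ref{prop:three} and Lemma~\ref{lem:det}. This gives (a), because $\beta(\sigma)=1$ when $\rho(\sigma)\in\cG(3)$. The scalars $\beta(\sigma)\in K^1$ act trivially on $\tilde\Omega$. So by~\eqref{eq:galois},
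\[
\tilde F_\phi(\bx)\in E(K)\otimes_\cO\CC=0 .
\]

Changing $\eta$ by $N(\Z_\ell)$, we may assume that $H$ is spanned by $e$ or by $f$. Then $M$ is as in~\eqref{eq:lattice}, with $\mathfrak a=\cO$ or $\ell^{-1}\cO$. Thus $\phi$ has the shape required in (b), with $\alpha_0$ a suitable generator of $\delta^{-1}\mathfrak a$. As $\phi_\ell$ varies, $\kappa$ stays fixed and $\theta_s$ runs over all sections of $\ell[0]$. Consider the three sections with divisors
\[
(\ell-2i)[0]+i[\delta^{-1}]+i[-\delta^{-1}],\qquad i=0,1,2 .
\]
Each satisfies (b). Their successive ratios are multiples of the Weierstrass function $\wp$, and $\wp(\zeta u)=\zeta\wp(u)$. So they are eigenvectors for $d(\mu_3)$ with the three different characters. The three resulting multipliers in (c) have absolute value at most $1$ and add up to $3$. One of them is therefore a unit, and Proposition~\ref{prop:nonzero} gives a contradiction.

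\smallskip
\emph{Split primes.} Take $w=1$. Passing to a component of $P$, we may regard it as a non-zero element of $\fl^{-1}L/L\subset V_\fl/L_\fl$ for a prime $\fl$ above $\ell$. Then $\lambda$ becomes $\varepsilon_\fl^{-1}$ or $\varepsilon_{\bar\fl}$. The space $V_\fl$ is isotropic for $\langle\ ,\ \rangle$. So, for a character $\xi$ of $\F_\ell^\times$, the vector
\[
\phi_\ell=\sum_{t\in\F_\ell^\times}\xi(t)\,h(tP)\phi_\ell^\circ
\]
is well defined. By Lemma~\ref{lem:local}(1), Proposition~\ref{prop:three} and~\eqref{eq:key}, $\rho$ acts on $\phi$ by $\xi^{-1}\circ\lambda$. This is unramified at $5$, so (a) holds. By~\eqref{eq:galois} and Lemma~\ref{lem:rank}, we can choose $\xi$ with any prescribed restriction to $\mu_3$ so that $\tilde F_\phi(\bx)=0$.

The group $N(\Z_\ell)$ acts on $L_\fl$ as the full unitriangular group. So we may assume that $P$ is $\varpi e$, $\varpi g$ or $\varpi f$, with $\varpi\in K_\fl$ of valuation $-1$. The abelian part of the Raynaud extension of $J$ is a twist of $E$. Hence the decomposition group at $5$ acts on $e^\perp/\cO e$ through $\mu_6$. Since $\lambda$ sends Frobenius to $(-5)^{\pm1}$ and $\ell\nmid5^6-1$, the case $P=\varpi g$ cannot occur.

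In the other two cases,~\eqref{eq:heis} gives (b), with $\theta_s$ of divisor $[0]$. If $P=\varpi f$, then $\alpha_0$ generates $(\delta\fl)^{-1}$, and the factor of $\kappa(\alpha)$ at $\ell$ is $\xi(\alpha\bmod\fl)$, extended by zero. If $P=\varpi e$, then $\alpha_0=\mp\delta^{-1}$, and for $\alpha\in\cO_\ell$ we have
\[
\phi_\ell(\alpha)=\sum_t\xi(t)\,\psi(t\Tr(\alpha\bar\varpi/\delta))\cdot\phi_\ell^\circ(0).
\]
These Gauss sums are algebraic integers, and the one at $\alpha=1$ divides $\ell$. So $|\kappa|\le1$, and the factor of $\kappa(\alpha)$ at $\ell$ is $\xi^{-1}(\alpha\bmod\bar\fl)$ for $\alpha\in\cO_\ell^\times$.

In both cases, the multiplier in (c) depends only on the restriction of $\xi$ to $\mu_3$, and its three possible values add up to $3$. We choose the restriction that makes it a unit. Proposition~\ref{prop:nonzero} again gives a contradiction.
\end{proof}

\subsection{Subgroups of prime power order}

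As in~\cite{DR}, we combine two theorems. By Faltings~\cite{Faltings}, the rational points of a surface of irregularity at least $3$ over a number field are not Zariski dense. By Cadoret and Tamagawa~\cite{CT}, for an abelian scheme over a curve over a number field and a fixed prime $\ell$, the subgroups $\Z/\ell^n\Z$ and $\mu_{\ell^n}$ of the fibres above rational points have bounded order.

\begin{prop}\label{prop:primary}
For every prime $\ell$ there is an $n$ such that no $J_{a,b}$ with $a,b\in K$ contains $\Z/\ell^n\Z$ or $\mu_{\ell^n}$.
\end{prop}

\begin{proof}
Consider the finite \'etale covers of the space of parameters $(a,b)$ that classify embeddings of $\Z/\ell^{4j}\Z$ or $\mu_{\ell^{4j}}$ in $J_{a,b}$. It suffices to show that, for large $j$, a smooth compactification of each complex component $Z$ has irregularity at least $3$. The relevant pairs $(a,b)$ then lie on finitely many curves, to which the theorem of Cadoret and Tamagawa applies.

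Identify $L$ with $\Hom_\cO(\H_1(E,\Z),\H_1(J,\Z))$ at a point of $Z$. By Lemma~\ref{lem:descent}, the monodromy group $\Gamma$ of $Z$ lies in the kernel of $\chi_{1,v}$. So it fixes $\phi=\phi_v\otimes\bigotimes_{p\ne3}\phi_p^\circ\in\cS_1$. It also fixes a class of order $\ell^{4j}$ in $V/L$. Multiplying a representative by $\ell^{3j}$ gives $y\in V_\ell$, of order $\ell^j$ modulo $L_\ell$, such that $\gamma y-y\in\ell^{3j}L_\ell$ for all $\gamma\in\Gamma$. By the Heisenberg relation, $\Gamma$ fixes $\phi^{(i)}=h(iy)\phi$ for every $i\in\Z$. The elements $F_{\phi^{(i)}}$ thus give holomorphic $1$-forms on a compactification of $Z$. The period map is dominant, so it is enough to find three of them that are linearly independent on $\cD$.

The translates of $e$ by $G(\Q)\cap\cG$ span $L$. After changing our identification, we may therefore assume that the coefficient $y_f$ of $f$ in $y$ has order $\ell^j$ in $K/\cO$. By~\eqref{eq:heis}, the set of $\alpha\in K$ with $\phi^{(i)}(\alpha)\ne0$ is the coset $\alpha_1-iy_f+\cO$, where $\alpha_1=\pm\delta^{-1}$. For $j$ large, some multiple of $y_f$ is represented by a non-zero complex number $\epsilon$ that is as small as we wish.

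The shortest elements of $\alpha_1+\cO$ are $\alpha_1$, $\zeta\alpha_1$ and $\zeta^2\alpha_1$. Their Euclidean inner products with $\epsilon$ have sum zero and do not all vanish. After possibly replacing $\epsilon$ by $-\epsilon$, the least of these products is negative and is attained only once. So the cosets $\alpha_1+t\epsilon+\cO$, for $t=1,2,3$, have unique shortest elements, of three different positive norms. By Lemma~\ref{lem:fj}, the positive parts of the corresponding expansions begin at three different indices. They are therefore linearly independent.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm}]
Proposition~\ref{prop:large} shows that the prime factors of $n$ are less than $6^6$. Proposition~\ref{prop:primary} bounds the exponent of each of these finitely many primes, so $n\le B$ for an absolute constant $B$. The group $J_{a,b}(K)_{\mathrm{tors}}$ then has exponent at most $B$, and it is generated by six elements.
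\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $\Br\bar X=0$. So, by purity, the residue along $C$ embeds $\Br U/\Br_1U$ in $\H^1(\bar C,\Q/\Z)^{\Gamma_K}$. Since $\H^1(\bar C,\Z/n\Z)=\Hom(\mu_n,J_{a,b}[n])$, an invariant class of order $n$ gives an embedding of $\mu_n$ in $J_{a,b}$ over $K$. By Theorem~\ref{thm}, the invariants form a subgroup of $(\Q/\Z)^6$ whose elements have order at most $B$. This proves the first bound.

Under the further hypotheses, $U$ has no non-constant units over $\bar k$, and $\Pic\bar U=\Pic\bar X/\Z C$ is free of rank at most $8$. The Hochschild--Serre spectral sequence embeds $\Br_1U/\Br k$ in $\H^1(k,\Pic\bar U)$. The Galois action factors through a finite group, whose order $r$ is at most that of the Weyl group of $E_8$. This cohomology group is killed by $r$, so it is a subquotient of $\Pic\bar U/r\Pic\bar U$ and has order at most $r^8$.
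\end{proof}

\begin{remark}
The number $6^6$ comes from counting points over $\F_{25}$, and we have not tried to lower it. The constant $B$ is not effective, because the proof of Proposition~\ref{prop:primary} relies on Faltings's theorems.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} M.~Bright and J.~Lyczak. A uniform bound on the Brauer groups of certain log K3 surfaces. \emph{Michigan Math. J.} 68, 2019.

\bibitem{CT} A.~Cadoret and A.~Tamagawa. Uniform boundedness of $p$-primary torsion of abelian schemes. \emph{Invent. Math.} 188:83--125, 2012.

\bibitem{DR} M.~Dimitrov and D.~Ramakrishnan. Uniform irreducibility of Galois action on the $\ell$-primary part of abelian $3$-folds of Picard type. arXiv:2511.04609.

\bibitem{Faltings} G.~Faltings. The general case of S.~Lang's conjecture. In \emph{Barsotti Symposium in Algebraic Geometry}. Academic Press, 1994.

\bibitem{GG} Z.~Gao and K.~Gu. Uniformity in rational torsion and small points on abelian varieties. arXiv:2608.22285.

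\bibitem{GR} S.~Gelbart and J.~Rogawski. $L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$. \emph{Invent. Math.} 105:445--472, 1991.

\bibitem{Kudla} S.~Kudla. Splitting metaplectic covers of dual reductive pairs. \emph{Israel J. Math.} 87:361--401, 1994.

\bibitem{Lan2} K.-W.~Lan. Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties. \emph{J. Reine Angew. Math.} 664:163--228, 2012.

\bibitem{Lan} K.-W.~Lan. \emph{Arithmetic compactifications of PEL-type Shimura varieties}. Princeton University Press, 2013.

\bibitem{Larsen} M.~Larsen. Arithmetic compactification of some Shimura surfaces. In \emph{The zeta functions of Picard modular surfaces}. CRM, Montr\'eal, 1992.

\bibitem{Liu} Y.~Liu. Fourier--Jacobi cycles and arithmetic relative trace formula (with an appendix by C.~Li and Y.~Zhu). \emph{Camb. J. Math.} 9:1--147, 2021. arXiv:2102.11518.

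\bibitem{LY} N.~Looper and J.~W.~Yap. Uniform boundedness of small points on abelian varieties over function fields. arXiv:2603.23396.

\bibitem{Mazur} B.~Mazur. Rational isogenies of prime degree. \emph{Invent. Math.} 44:129--162, 1978.

\bibitem{Merel} L.~Merel. Bornes pour la torsion des courbes elliptiques sur les corps de nombres. \emph{Invent. Math.} 124:437--449, 1996.

\bibitem{MR} V.~K.~Murty and D.~Ramakrishnan. The Albanese of unitary Shimura varieties. In \emph{The zeta functions of Picard modular surfaces}. CRM, Montr\'eal, 1992.

\bibitem{RSZ} M.~Rapoport, B.~Smithling and W.~Zhang. Arithmetic diagonal cycles on unitary Shimura varieties. \emph{Compos. Math.} 156:1745--1824, 2020.

\bibitem{Rubin} K.~Rubin. Elliptic curves with complex multiplication and the conjecture of Birch and Swinnerton-Dyer. \emph{Invent. Math.} 64:455--470, 1981.

\bibitem{Schaefer} E.~F.~Schaefer. Computing a Selmer group of a Jacobian using functions on the curve. \emph{Math. Ann.} 310:447--471, 1998.

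\bibitem{ST} J.-P.~Serre and J.~Tate. Good reduction of abelian varieties. \emph{Ann. of Math.} 88:492--517, 1968.

\bibitem{Shimura} G.~Shimura. Automorphic forms and the periods of abelian varieties. \emph{J. Math. Soc. Japan} 31:561--592, 1979.

\bibitem{VA} A.~V\'arilly-Alvarado. Arithmetic of K3 surfaces. In \emph{Geometry over nonclosed fields}. Springer, 2017.

\end{thebibliography}

\end{document}
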